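\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\I}{\mathcal I}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ac}{ac}
\newcommand{\heading}[1]{\bigskip\begin{center}\textsc{#1}\end{center}\medskip}

\begin{document}

\title{\textbf{The holomorphy conjecture fails\\ from dimension three on}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\footnotesize\noindent\emph{\textbf{Abstract.---} Lemahieu and Van Proeyen
proved the holomorphy conjecture for ideals in two variables. We show that the
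conjecture holds in $n$ variables if and only if $n\le 2$. For every $n\ge3$
and every even order $d\ge4$ it fails for an isolated hypersurface singularity.
The examples in three variables also disprove Denef's original $p$-adic
conjecture. Moreover, every order $d\ge2$ admits a counterexample in $p+2$
variables, where $p$ is the least prime factor of $d$.}}

\heading{0. Introduction}

\noindent The Igusa zeta function of a polynomial can be twisted by a character
of order $d$, and the topological zeta function has a corresponding twist
$Z^{(d)}_{top}$. In an embedded resolution, only the components whose
multiplicity is divisible by $d$ can produce poles of these functions. The same
multiplicities govern the orders of the eigenvalues of monodromy. Denef's
holomorphy conjecture \cite[Conjecture 4.4.2]{De91} asserts that there is no pole
unless $d$ divides the order of such an eigenvalue.

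In its $p$-adic or its topological form, the conjecture is known for plane
curves \cite{Ve93}, for large classes of homogeneous polynomials \cite{RV}, for
surfaces that are general for a toric idealistic cluster \cite{LV} and for
nondegenerate surfaces \cite{CIL}. Recently Artal Bartolo, Gonz\'alez P\'erez,
Gonz\'alez Villa and Le\'on Cardenal \cite{AGGL} added suspensions of plane
curves and L\^e--Yomdin surfaces to this list. Lemahieu and Van Proeyen
\cite{LVP} extended the topological conjecture to ideals in
$\C[x_1,\ldots,x_n]$ and proved it for $n=2$.

In this article we decide their conjecture for all remaining $n$: it is false
as soon as $n\ge3$. It fails for isolated surface singularities in $\C^3$, and
so does the $p$-adic conjecture. Nor can it be saved by a restriction on $d$
alone, since it fails for every $d\ge2$ in a suitable dimension. In particular,
for each prime $p$ there is a polynomial with $Z_{top}^{(p)}\neq0$ whose
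eigenvalues of monodromy near the origin all have order prime to $p$.

The closest earlier work concerns suspensions. Denef and Veys \cite{DV} showed
that the conjecture passes from $f$ to $f+u^k$ for $k\ge3$. For $k=2$ there is
an obstacle, because a change of sign can halve the order of an eigenvalue. It
is shown in \cite{AGGL} that this does no harm for functions on a smooth
surface. Our examples in dimension three exploit the same obstacle for a
function on a singular surface. Odd $d$ requires a different construction,
based on the discriminant of polynomials of degree $p$.

Section 1 contains the statements and Section 2 the tools. We treat dimension
three in Section 3 and arbitrary $d$ in Section 4.

\heading{1. The holomorphy conjecture}

\noindent Let $\I\subset\C[x_1,\ldots,x_n]$ be a nonzero ideal vanishing at the
origin, and let $\psi$ be a log-principalisation of $\I$, with components
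$E_i$. Write $N_i$ and $\nu_i-1$ for the multiplicities of $\psi^*\I$ and
$\psi^*(dx_1\wedge\cdots\wedge dx_n)$ along $E_i$. Write $E_I^\circ$ for the
set of points that lie on $E_i$ exactly when $i\in I$. Following
\cite{DL92,LVP}, put
\[
Z^{(d)}_{top,\I}(s)=\sum_{I:\ d\mid N_i\ \forall i\in I}
\chi\bigl(E_I^\circ\cap\psi^{-1}\{0\}\bigr)\prod_{i\in I}\frac1{N_is+\nu_i}.
\]
This function tends to $0$ at infinity, so it is holomorphic on $\C$ only if it
is zero. The eigenvalues of monodromy of $\I$ are those of Verdier \cite{Ver}.
For a principal ideal $(f)$ they are the eigenvalues of the local monodromy of
$f$ on the cohomology of its Milnor fibres.

\begin{conjecture}[Holomorphy Conjecture, \cite{LVP}]\label{conj}
If no eigenvalue of monodromy of $\I$ over the origin has order divisible by
$d$, then $Z^{(d)}_{top,\I}$ is holomorphic on $\C$.
\end{conjecture}

One often also takes the eigenvalues at nearby points into account, which gives
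a weaker conjecture. We disprove that version too. Say that a polynomial $f$
with $f(0)=0$ is a \emph{counterexample of order $d$} if
$Z^{(d)}_{top,f}\neq0$ and no eigenvalue of monodromy of $f$, at any point of
$f^{-1}\{0\}$ near the origin, has order divisible by $d$. Our results are the
following.

{\itshape
\begin{enumerate}
\item For all $n\ge3$ and all even $d\ge4$ there is a counterexample of order
$d$ in $n$ variables with an isolated singularity. Conjecture \ref{conj} holds
in $n$ variables if and only if $n\le2$.
\item For all even $d\ge4$, the $p$-adic holomorphy conjecture fails in three
variables for characters of order $d$.
\item For all $d\ge2$, all primes $p\mid d$ and all $n\ge p+2$ there is a
counterexample of order $d$ in $n$ variables.
\end{enumerate}}

\noindent We do not determine the least possible number of variables when
$d=2$ or $d$ is odd.

\medskip\noindent\textbf{Example.} The polynomial
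\[
f=(y^2+x^3+z^5)^2+z^{10}(z-x)+x^{12}
\]
has an isolated singularity at the origin. No eigenvalue of its monodromy has
order divisible by $22$, and yet
\[
Z^{(22)}_{top,f}(s)=\frac{-1}{(33s+17)(11s+6)}.
\]
This is the case $(a,k,l,m,K,c)=(0,3,5,5,12,1)$ of Theorem \ref{three}. \qed

\heading{2. Preliminary results}

\noindent We need zeta functions on singular varieties. Let $f$ be a regular
function on a complex variety $V$ such that $\{f\ne0\}$ is smooth and dense.
Let $\omega\neq0$ be a regular form of top degree on $\{f\neq0\}$. Take a log
resolution $\psi$ of $f$ and $\omega$, and define $(N_i,\nu_i)$ from
$\psi^*f$ and $\psi^*\omega$. We allow $N_i=0$, and then $\nu_i\ge1$. For a
constructible set $T\subset\{f=0\}$ put
\[
Z_T^{(d)}(f,\omega;s)=\sum_{I:\ d\mid N_i\ \forall i\in I}
\chi\bigl(E_I^\circ\cap\psi^{-1}T\bigr)\prod_{i\in I}\frac1{N_is+\nu_i}.
\]
This is independent of $\psi$ by weak factorization \cite{AKMW} and the
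computation for one blowing-up in \cite[\S1]{LVP}, which is a formal identity
in the numerical data. Using a log resolution of $f$ alone that is an
isomorphism over $\{f\ne0\}$, we also put
\[
\A_T^{(d)}(f)=\sum_{i:\ d\mid N_i}
\chi\bigl(E_i^\circ\cap\psi^{-1}T\bigr)\,\Lambda_{N_i},
\]
where the $\Lambda_N$ are independent symbols. By A'Campo's formula \cite{AC},
the monodromy zeta function at a point $v$ is obtained from $\A_v^{(1)}$ by
reading $\Lambda_N$ as a factor $1-t^N$. By M\"obius inversion, $\A^{(d)}_v$
records exactly the multiplicities in this function of the roots of unity of
order divisible by $d$.

The invariants $Z^{(d)}_v$ and $\A^{(d)}_v$ depend only on the \'etale germ at
$v$, and do not change when $f$ and $\omega$ are multiplied by units. The
invariants of $T$ are their integrals over $T$ with respect to the Euler
characteristic. If $\rho:V'\to V$ is proper, birational and an isomorphism over
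$\{f\neq0\}$, then $T$ and $\rho^{-1}T$ have the same invariants. For $Z^{(d)}$
the last condition on $\rho$ is not needed when $V'$ is smooth. These facts
follow from the definitions, and are the stratification principle of
\cite{ACLM}. When $d$ is fixed, we call $T$ \emph{negligible} if
$Z_T^{(d)}=0$ and $\A_T^{(d)}=0$.

\begin{lemma}\label{eigen}
A polynomial $f$ is a counterexample of order $d$ if and only if
$Z^{(d)}_{top,f}\ne0$ and $\A^{(d)}_v(f)=0$ for all $v\in f^{-1}\{0\}$ near the
origin.
\end{lemma}

\noindent\emph{Proof.} An eigenvalue of monodromy at a point is a zero or a pole
of the monodromy zeta function at points arbitrarily close to it. This
consequence of the perversity of nearby cycles is due to Denef
\cite[Lemma 4.6]{De93}; see also \cite[Lemma 1.3]{Ve07}. \qed

\begin{lemma}\label{action}
Suppose that $\omega$ has no zeros on $\{f\neq0\}$, and that $\C^*$ acts on $V$
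so that $f$ is homogeneous of a weight not divisible by $d$. Then every
invariant constructible set $T\subset\{f=0\}$ is negligible.
\end{lemma}

\noindent\emph{Proof.} Take $\psi$ equivariant. At a fixed point in $E_I^\circ$
the weight of $f$ is an integer combination of the $N_i$, $i\in I$. So if $d$
divides all these $N_i$, then $E_I^\circ\cap\psi^{-1}T$ has no fixed point, and
its Euler characteristic is zero. \qed

\medskip
Next consider a binomial $f=c_1x^\alpha+c_2x^\beta$ on $(\C^n,0)$, where
$c_1,c_2$ are units and neither monomial divides the other. Let
$\omega=\prod x_i^{\nu_i-1}\,dx$ with $\nu_i\ge1$. The Newton polyhedron has
three compact faces $\tau$, namely two vertices and one edge. Let
$C_\tau\subset\mathbb R^n_{\ge0}$ be the dual cone of $\tau$, with the volume
normalized by the lattice points in its span. Put
\[
N(v)=\min(\alpha\cdot v,\beta\cdot v),\qquad
N_\tau=\gcd N(C_\tau\cap\Z^n),\qquad
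J_\tau=\int_{C_\tau}e^{-sN(v)-\nu\cdot v}\,dv .
\]
Let $\varepsilon_\tau=1$ for a vertex, and let $-\varepsilon_\tau$ be the
lattice length for the edge. The next lemma is the binomial case of the
formulas of Denef--Loeser \cite[Th\'eor\`eme 5.3]{DL92} and Varchenko
\cite{Va}; compare also \cite{AGGL}.

\begin{lemma}\label{binomial}
For $d\ge2$ we have $Z_0^{(d)}=\sum_{d\mid N_\tau}\varepsilon_\tau J_\tau$.
Moreover $\A^{(d)}_0=\sum\varepsilon_\tau\Lambda_{N_\tau}$, summed over the
faces with $d\mid N_\tau$ that lie in a coordinate subspace of dimension
$\dim\tau+1$.
\end{lemma}

\noindent\emph{Proof.} The second formula is Varchenko's. For the first, use a
regular subdivision of the dual fan. The strict transform has multiplicity one
and does not contribute. Its complement in a torus orbit over the origin has
Euler characteristic $\varepsilon_\tau$ if the cone of the orbit has full
dimension in $C_\tau$, and zero otherwise. In the first case the multiplicities
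$N_i$ of the rays of the cone have greatest common divisor $N_\tau$, and
$\prod(N_is+\nu_i)^{-1}$ is the integral over that cone. \qed

\begin{corollary}\label{square}
Let $d\ge3$ and $f=c_1x^Au^2+c_2x^N$, where $x=(x_i)_{i\in I}$ and $u$ are part
of a coordinate system, $I\neq\emptyset$, and all $B_i=N_i-A_i$ are positive.
Let $\omega$ have divisor $\sum_{i\in I}(\nu_i-1)\{x_i=0\}$. Put
$N_I=\gcd(N_i)$ and $J=\prod_{i\in I}(N_is+\nu_i+B_i/2)^{-1}$. Write
$[\,\cdot\,]$ for $1$ or $0$ according as a condition holds or not.
\begin{enumerate}
\item If all $B_i$ are even, then $Z_0^{(d)}=-[d\mid N_I]\,J$.
\item Otherwise $Z_0^{(d)}=\bigl([d\mid N_I]-\frac12[d\mid N']\bigr)J$, where
$N'=\gcd\{N\cdot v: v\in\Z^I,\ B\cdot v\text{ even}\}$.
\end{enumerate}
If $|I|\ge2$, then $\A_0^{(d)}=0$. If $|I|=1$, then $\A_0^{(d)}$ consists of the
terms of index divisible by $d$ in $-\Lambda_N$ in case 1, and in
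$\Lambda_N-\Lambda_{2N}$ in case 2.
\end{corollary}

\noindent\emph{Proof.} The vertex $x^Au^2$ has $N_\tau\mid2$. The vertex $x^N$
has $(N_\tau,J_\tau)=(N_I,J)$. For the edge,
$(\varepsilon_\tau,N_\tau,J_\tau)$ equals $(-2,N_I,J)$ in case 1 and
$(-1,N',J/2)$ in case 2. \qed

\medskip
We now change the dimension and the order of a counterexample. The zeta function
identities in the next proof are instances of the formulas for $u^a(f+u^e)$
developed in \cite{AGGL}.

\begin{lemma}\label{change}
Let $f$ be a counterexample of order $d\ge2$, and let $u$ be a new variable.
\begin{enumerate}
\item For $r\geq1$, the power $f^r$ is a counterexample of order $rd$.
\item If $f$ has an isolated singularity, then $f+u^r$ is a counterexample of
order $d$ with an isolated singularity for all large primes $r$.
\item If $d=pe$, where $p$ is prime and $e>1$ is a power of $p$, then
$u(f+u^e)$ is a counterexample of order $p$.
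\end{enumerate}
\end{lemma}

\noindent\emph{Proof.} Part 1 follows from Lemma \ref{eigen}, since all $N_i$
are multiplied by $r$. For the other parts let $\psi$ be a log resolution of
$f$ that is an isomorphism over $\{f\neq0\}$. Pull back by
$\rho=\psi\times\mathrm{id}_\C$, and apply Lemma \ref{binomial} at the points
of $E_I^\circ\times\{0\}$.

For part 2 take $r$ prime to $d$ and to all $N_i$. The vertices of $x^N+u^r$
have $N_\tau=N_I$ and $N_\tau=r$. The edge has length one and $N_\tau=rN_I$,
and its $J_\tau$ is $1/r$ times that of the vertex $x^N$. Therefore
\[
Z^{(d)}_{top,f+u^r}(s)=(1-1/r)\,Z^{(d)}_{top,f}(s+1/r)\neq0 .
\]
By the Sebastiani--Thom theorem \cite{ST}, the eigenvalues of $f+u^r$ are
products of eigenvalues of $f$ and $r$th roots of unity. Their orders are not
divisible by $d$.

For part 3 put $F=u(f+u^e)$. The vertices of $u(x^N+u^e)$ have $N_\tau=1$ and
$N_\tau=e+1$. The edge has length $\gcd(N_I,e)$ and
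$N_\tau=(e+1)N_I/\gcd(N_I,e)$. This number is divisible by $p$ exactly when
$pe\mid N_I$. Hence
\[
Z^{(p)}_{top,F}(s)=-e\,Z^{(pe)}_{top,f}\Bigl(\frac{(e+1)s+1}{e}\Bigr)\ne0 .
\]
We may also compute $\A^{(p)}$ after pulling back by $\rho$. Indeed, nearby
cycles commute with $R\rho_*$, and the cone of $\Q\to R\rho_*\Q$ is the
pull-back of a complex supported on $\{f=0\}$. On its support $F=u^{e+1}$, so
its nearby cycles have only $(e+1)$th roots of unity as eigenvalues. Thus
$\A^{(p)}_{(v,0)}(F)$ arises from $\A^{(pe)}_v(f)=0$ by the substitution
$\Lambda_N\mapsto-e\Lambda_{(e+1)N/e}$. Outside $\{f=u=0\}$ the hypersurface
$F=0$ is smooth, and Lemma \ref{eigen} applies. \qed

\heading{3. Holomorphy conjecture for ideals in $\C[x,y,z]$}

\noindent Fix an even integer $d\ge4$. Put $a=1$ if $4\mid d$, and $a=0$
otherwise. Choose coprime odd integers $3\le k<l$ such that
\[
d\nmid D:=2k(a+2l).
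\]
This is automatic if $a=1$. If $a=0$, then $d$ has an odd prime factor, and it
suffices to take $k$ and $l$ prime to $d$. Next choose an odd multiple $h$ of
$d/2$ with $h>a+2l$. Then $h=a+2m+1$ with $m\ge l$, and for $j\in\Z$ we have
\begin{equation}\label{parity}
d\mid hj\iff j\text{ is even}.
\end{equation}
For $c\in\C^*$ and an integer $K>h$ prime to $h$, put
\[
g=y^2+x^k+z^l,\qquad f=z^a\bigl(g^2+z^{2m}(z-x)\bigr)+c\,x^K .
\]

\begin{theorem}\label{three}
If $a=1$, assume that $K$ is sufficiently large. Then $f$ has an isolated
singularity at the origin and is a counterexample of order $d$. With
$\sigma=hs+m+\frac12$ one has
\[
Z^{(d)}_{top,f}(s)=\frac{-(k-1)(l-k)}{(2k\sigma+2k+2l-kl)(2\sigma+4-k)} .
\]
\end{theorem}

\noindent\emph{Proof.} \emph{Step 1: a toric modification.} We regard
$v\in\Z^3_{\ge0}$ as a monomial valuation, and write $|v|$ for the sum of its
entries. The dual fan of $g$ has rays $e_1,e_2,e_3$ and $v_1=(2l,kl,2k)$. The
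vector $v_2=(2,k,2)$ lies in the wall $\langle v_1,e_3\rangle$. Subdivide at
$v_2$, and then refine to a regular fan without subdividing the regular cones
$\langle e_i,e_j\rangle$ and $\langle v_2,e_3\rangle$. The resulting map
$\pi:\tilde X\to\C^3$ is an embedded resolution of $S=\{g=0\}$ and an
isomorphism outside the origin. Our assumption on $K$ is that
\begin{equation}\label{largeK}
Kv(x)>a\,v(z)+2v(g)\quad\text{for all exceptional rays }v.
\end{equation}
For $a=0$ this is automatic, because $v(g)\le k\,v(x)$ and $K>2k$.

The strict transform $\tilde S$ is smooth and transversal to the torus orbits.
It meets $\pi^{-1}\{0\}$ in a curve $E_1$ belonging to $v_1$ and in three chains
of curves belonging to the rays inside the walls $\langle v_1,e_i\rangle$. The
Newton triangle of $g$ is unimodular, since $2,k,l$ are pairwise coprime. So
$\tilde S$ meets the orbit of $v_1$ in $\mathbb P^1$ minus three points. It
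meets the orbit of a ray inside a wall in a copy of $\C^*$, and the orbit of a
two-dimensional cone in a wall in one point. The lattices of the three walls
have the bases
\[
\{e_1,(0,l,2)\},\qquad\{e_2,(l,0,k)\},\qquad\{e_3,(2,k,0)\}.
\]
From these we read off the following facts.
\begin{itemize}
\item The cone $\langle v_1,e_1\rangle$ has determinant $k$. All its rays have
$v(z)$ even, and the neighbour of $e_1$ has $v(z)=2$.
\item The cone $\langle v_1,e_2\rangle$ has determinant $2$. Adjacent rays in it
never both have $v(z)$ even, and the neighbour of $e_2$ has $v(z)=k$.
\item The cone $\langle v_1,v_2\rangle$ has determinant $2(l-k)$. Adjacent rays
in it never both have $v(z)$ even.
\end{itemize}
All exceptional rays in these three cones satisfy $v(x)\ge v(z)$, with equality
only for $v_2$. On the curve $E_2$ belonging to $v_2$, the function $x/z$ is an
isomorphism to $\mathbb P^1$. It vanishes where $E_2$ meets the rest of its
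chain. Let $Q_1,Q_\infty\in E_2$ be the points where it equals $1$ and
$\infty$. The point $Q_\infty$ belongs to the cone $\langle v_2,e_3\rangle$.

\smallskip\noindent\emph{Step 2: the negligible parts.} At a point of
$\pi^{-1}\{0\}\setminus\tilde S$ the function $g$ is a monomial times a unit.
Since $v(g)\le l\,v(z)$ and $m\ge l$, the quotient $z^{2m}(z-x)/g^2$ is regular
and vanishes there. By (\ref{largeK}) the quotient $f/(z^ag^2)$ is a unit with
value $1$, unless $a=1$ and the point lies on the strict transform
$\{\zeta=0\}$ of $\{z=0\}$. In that case the term $cx^K$ is absorbed by a change
of the coordinate $\zeta$. So $f$ and $z^ag^2$ have the same local invariants
on $\pi^{-1}\{0\}\setminus\tilde S$. This set is invariant under the
$\C^*$-action with weights $v_1$, for which $z^ag^2$ has weight $D$. It is
negligible by Lemma \ref{action}.

Let $u$ be a local equation of $\tilde S$, and $t$ one of the divisor of $v_2$.
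Up to a unit in front of each monomial, $f$ equals
\[
t^{2a+4k}u^2+t^{2h}\xi\quad\text{at }Q_1,\qquad
t^{2a+4k}\zeta^au^2+t^{2h}\zeta^{h-1}+t^{2K}\quad\text{at }Q_\infty .
\]
Here $\xi=1-x/z+cx^K/z^h$ is the third coordinate at $Q_1$. In both cases the
exponent vectors are linearly independent. So the units can be made constant by
multiplying the coordinates by units. The first polynomial has weight $2$ for
the weights $(0,1,2)$ of $(t,u,\xi)$. The second has weight $2K(h-1)$ if $t$
has weight $h-1$, $\zeta$ has weight $2(K-h)$ and $u$ has weight
$(K-a-2k)(h-1)-a(K-h)$. As $d\mid2h$ and $\gcd(2K(h-1),2h)=2<d$, both points
are negligible by Lemma \ref{action}.

\smallskip\noindent\emph{Step 3: the remaining points.} Take any other point of
$\tilde S\cap\pi^{-1}\{0\}$. There
$z^{a+2m}(z-x)+cx^K$ is $z^h$ times a unit. So Corollary \ref{square} applies.
An exceptional divisor through the point, with ray $v$, has
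\[
N=h\,v(z),\qquad B=(2m+1)v(z)-2v(g)>0,\qquad \nu=|v| .
\]
Thus $B\equiv v(z)\bmod 2$, and $Ns+\nu+B/2$ equals
\[
\kappa(v):=\sigma\,v(z)+|v|-v(g).
\]
If some $v(z)$ is odd, then $N'=2N_I$. By (\ref{parity}), the local zeta
function is therefore $-\prod\kappa(v)^{-1}$ if all the $v(z)$ are even, and
$-\frac12\prod\kappa(v)^{-1}$ otherwise. At a point on a single exceptional
divisor, $\A^{(d)}$ equals $-\Lambda_{hv(z)}$ for $v(z)$ even and
$-\Lambda_{2hv(z)}$ for $v(z)$ odd. At the other points $\A^{(d)}=0$.

The function $\kappa$ is linear on each wall, and
$\kappa(e_1)=\kappa(e_2)=1$. Put
\[
\kappa_1=\kappa(v_1)=2k\sigma+2k+2l-kl,\qquad
\kappa_2=\kappa(v_2)=2\sigma+4-k .
\]
Consider a regular subdivision of a cone $\langle v,v'\rangle$ in a wall. The
sum of $1/(\kappa(w)\kappa(w'))$ over its cones $\langle w,w'\rangle$ equals
$\det(v,v')/(\kappa(v)\kappa(v'))$, as both compute $\int e^{-\kappa}$. The
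strata $\C^*$ contribute nothing. We obtain the following contributions.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|c|c}
 & Z^{(d)} & \A^{(d)}\\ \hline
E_1\text{ minus three points} & 1/\kappa_1 & \Lambda_{2kh}\\
\text{the chain in }\langle v_1,e_1\rangle & -k/\kappa_1 & -\Lambda_{2h}\\
\text{the chain in }\langle v_1,e_2\rangle & -1/\kappa_1 & -\Lambda_{2kh}\\
\text{the chain in }\langle v_1,v_2\rangle & -(l-k)/(\kappa_1\kappa_2) & 0\\
E_2\text{ minus three points} & 1/\kappa_2 & \Lambda_{2h}
\end{array}
\]
The last column adds up to $\A_0^{(d)}(f)=0$. Since
$\kappa_1-k\kappa_2=(l-k)(2-k)$, the middle column adds up to
$-(k-1)(l-k)/(\kappa_1\kappa_2)$.

In each local form of Steps 2 and 3, the hypersurface $f=0$ is smooth outside
the exceptional divisor. As $\pi$ is proper, the singularity is isolated. We
conclude by Lemma \ref{eigen}. \qed

\begin{corollary}
For all $n\ge3$ and all even $d\ge4$ there is a counterexample of order $d$ in
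$n$ variables with an isolated singularity. Conjecture \ref{conj} holds for all
ideals in $\C[x_1,\ldots,x_n]$ if and only if $n\le2$.
\end{corollary}

\noindent\emph{Proof.} For $n\ge3$ combine Theorem \ref{three} and part 2 of
Lemma \ref{change}. The case $n=1$ is immediate, and the case $n=2$ is the main
theorem of \cite{LVP}. \qed

\medskip
We turn to the $p$-adic statement. For a character $\vartheta$ of $\Z_p^\times$
and $\ac(b)=b\,p^{-\ord b}$, the local Igusa zeta function
\[
Z_p(\vartheta,s)=\int_{(p\Z_p)^3}\vartheta(\ac f)\,|f|^s\,|dx\,dy\,dz|
\]
is rational in $p^{-s}$ \cite{Ig}. Denef's conjecture says that, for almost all
$p$, it is holomorphic on $\C$ unless the order of $\vartheta$ divides the order
of an eigenvalue of monodromy at some complex point of $f^{-1}\{0\}$. By
\cite{Ve93}, the number of variables in the next theorem is minimal.

\begin{theorem}
Let $f$ be as in Theorem \ref{three}, with $c$ an integer outside a finite set.
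Then no eigenvalue of monodromy at any complex point of $f^{-1}\{0\}$ has order
divisible by $d$. Nevertheless $Z_p(\vartheta,s)$ has a pole for all large
primes $p\equiv1\bmod d$ and all $\vartheta$ of order $d$.
\end{theorem}

\noindent\emph{Proof.} On $\{x\neq0\}$ the surfaces $f=0$, for varying $c$, are
the fibres of one function. So almost all of them are smooth there. On
$\{x=0\}$ we have $\partial f/\partial x=-z^{a+2m}$. On $\{x=z=0\}$ we have
$f=y^4$ if $a=0$, and $\partial f/\partial z=y^4$ if $a=1$. Hence the origin is
the only singular point, and the first claim follows from Theorem \ref{three}.

For large $p$ the constructions in the proof of Theorem \ref{three} have good
reduction. We split the integral over the residue classes of the points of
$\pi^{-1}\{0\}(\F_p)$. On a class outside $\tilde S$, the functions $f$ and
$z^ag^2$ give the same integral. Indeed, either their quotient is $1$ modulo
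$p$, or both are monomials with an exponent equal to one and both integrals
vanish. The action of $\lambda\in\Z_p^\times$ with weights $v_1$ preserves the
union of these classes and multiplies $\vartheta(\ac z^ag^2)$ by
$\vartheta(\lambda)^D$. So their total contribution is zero. The classes of
$Q_1$ and $Q_\infty$ contribute zero in the same way, by Hensel's lemma and the
actions of Step 2.

Let $\eta$ be the quadratic character and
$\mathcal J=\sum_{b\in\F_p}\eta(b)\vartheta(1+b)$. This Jacobi sum is nonzero.
For $\gamma\in\Q_p^\times$, integrate over any ball about $0$ that contains
$\{|b|^2\le|\gamma|\}$. One gets
\[
\int\vartheta(\ac(b^2+\gamma))\,|b^2+\gamma|^s\,|db|=|\gamma|^{s+1/2}\cdot
\begin{cases}
p^{-1/2}\,\vartheta(\ac\gamma)&\text{if }\ord\gamma\text{ is odd},\\
p^{-1}\mathcal J\,(\vartheta\eta)(\ac\gamma)&\text{if }\ord\gamma\text{ is even}.
\end{cases}
\]
Here the region $|b|^2>|\gamma|$ gives zero because $\vartheta^2\ne1$, and the
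residue classes of the roots of $b^2+\gamma$ give zero because $\vartheta\ne1$.

On each remaining class $f=z^a(g^2+\beta z^{2m+1})$, with a unit
$\beta\equiv1-x/z\bmod p$. Multiplying $u$ by a unit that is $1$ modulo $p$, we
may replace $z$ and $\beta$ in the integrand by their values at $u=0$. Now
integrate over $g$, and note that $\vartheta^h=\eta$. This expresses
$Z_p(\vartheta,s)$ as a power series in $p^{-\sigma}$, graded by $\ord z$. The
coefficient of $p^{-2r\sigma}$ is $p^{-1}\mathcal J\,b_r$, where
\[
b_r=\int_{\{(x,y,z)\in S(\Q_p)\,:\ \ord z=2r,\ |x|\le|z|\}}
(\vartheta\eta)(1-x/z\bmod p)\ \Bigl|\frac{dx\,dz}{y}\Bigr| .
\]

If $ik<rl$, the part of $S(\Q_p)$ with $\ord z=2r$ and $\ord x=2i$ has measure
$m_i=(1-p^{-1})^2p^{-2r+i(k-2)}$. For $i=r$ the residue of $x/z$ is
equidistributed in $\F_p^\times$, so this part contributes $-m_r/(p-1)$ to
$b_r$. Where $|x|<|z|$ the integrand is $1$. For large $r$ we therefore have
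\[
b_r\ge m_{r+1}-m_r/(p-1)>0 .
\]
So $Z_p(\vartheta,s)$ is a rational power series in $p^{-s}$ that is not a
polynomial, and it has a pole. \qed

\heading{4. Holomorphy conjecture for arbitrary $d$}

\noindent Let $p$ be an odd prime. We first construct a counterexample of order
$p$ on a singular hypersurface, and then transfer it to affine space. Put
$q=p-1$ and $K=q^2$. For $a=(a_2,\ldots,a_p)\in\C^q$ let
\[
P(\xi,\theta)=\xi^p+a_2\xi^{p-2}\theta^2+\cdots+a_p\theta^p ,
\]
and let $\Delta(a)$ be the discriminant of $P(\xi)=P(\xi,1)$. Put
$w=\Delta(a)-z^K$. For a positive integer $j$ define
\[
G=P(x,w)-w\,z^{q(j+K+1)}\in\C[a,x,z],\qquad Y=\{G=0\}\subset\C^{p+1},
\]
and let $\omega=da\wedge dx\wedge dz/dG$.

\begin{proposition}\label{singular}
For large $j$, the hypersurface $Y\setminus\{z=0\}$ is smooth near $\{z=0\}$.
Moreover $\A^{(p)}_v(z)=0$ for all $v\in Y\cap\{z=0\}$, whereas
$Z_0^{(p)}(z,\omega;s)\ne0$.
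\end{proposition}

\noindent\emph{Proof.} \emph{Step 1: a modification of $Y$.} The family of
plane curves
\[
\mathcal B=\{(a,(\xi:\theta:\eta))\in\C^q\times\mathbb P^2:\
P(\xi,\theta)=\theta\eta^q\}
\]
has a smooth total space, and its fibres over $\{\Delta\ne0\}$ are smooth. Let
$V$ be the quotient of
$\{(a,(\xi:\theta:\eta),z,t)\in\mathcal B\times\C^2:(a,z)\ne0\}$ by the action
of $\C^*$ with weights
\[
a_i:\ qi,\qquad(\xi,\theta,\eta):\ (q,0,p),\qquad z:\ p,\qquad t:\ -1 .
\]
It is projective over the weighted blowing-up of the $(a,z)$-space. The function
$f=t^pz$ is invariant, and $w$ has weight $pK$. Define the hypersurface
\[
W=\{w\eta=f^jz^{K+1}\theta\}\subset V .
\]
The functions $t^{qi}a_i$, $t^{pK+q}w\xi/\theta$ and $f$ are regular on $W$ and
define a proper map $W\to Y$. It is an isomorphism over $\{z\neq0\}$, with
inverse given by $t=1$ and $(\xi:\theta:\eta)=(x:w:z^{j+K+1})$. The fibre over
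the origin is $W\cap\{t=0\}$. So we may work with $(W,f,\omega)$.

Let $H_1,H_2,H_3$ be the reduced divisors $\{w=0\}$, $\{\eta=0\}$,
$\{\theta=0\}$ of $V$. On $\{f\neq0\}\cong\mathcal B\times\C^*$ they are smooth
and have normal crossings, and $H_2\cap H_3=\emptyset$. On this open set the
rational function $\varphi=w\eta/(z^{K+1}\theta)$ has divisor $H_1+H_2-pH_3$.
The hypersurface $W$ is the closure of $\{\varphi=f^j\neq0\}$.

\smallskip\noindent\emph{Step 2: local symmetries of $V$.} Call a point
$v\in V$ with $f(v)=0$ \emph{special} if $z=0$ at $v$ or if the stabilizer
$\Gamma\subset\C^*$ of a lift of $v$ is nontrivial. We claim that the \'etale
germ of $V$ at a special point has a model with a $\C^*$-action such that the
point is fixed, the $H_i$ are invariant, and $f$ is, up to a unit, homogeneous
of weight prime to $p$. The germ is the quotient by $\Gamma$ of a slice
transversal to the orbit of the lift.

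Suppose that $z\ne0$ or $\Delta\ne0$ at $v$. Take the slice on which $z$ is
constant if $z\neq0$, and the slice on which $\Delta$ is constant otherwise. On
it $\{tz=0\}$ and the $H_i$ have normal crossings. Their equations can be
completed to a system of coordinates that are eigenfunctions of $\Gamma$. So
the germ is toric. If $z=0$, we scale the coordinate $z$. If $z\ne0$, then
$\Gamma=\mu_p$ acts faithfully on $t$. Hence $f=t^p$ is a primitive character of
the quotient torus, and has weight one for some one-parameter subgroup.

Now suppose that $z=\Delta=0$ at $v$. As $a\ne0$, the polynomial $P(\xi)$ has at
least two distinct roots. Let $k$ be the largest multiplicity of a root, and $r$
the number of roots with this multiplicity. Then $2\le k<p$ and $r<p$.
\'Etale locally we can write $P(\xi)=\prod_iP_i(\xi-c_i)$, with one factor for
each distinct root, where $P_i$ is monic and has no subleading term. The
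coefficients of the $P_i$, together with the $c_i$ subject to
$\sum c_i\deg P_i=0$, are coordinates on $\C^q$. Take the slice on which
$\prod_{i\ne i'}(c_i-c_{i'})$ is constant.

We have $\Delta=U\prod_i\Delta(P_i)$ with a unit $U$. If $\eta=0$ at $v$, then
$\mathcal B$ is given in the chart $\theta=1$ by $\eta^q=U'P_i(\xi-c_i)$, for
some $i$ and a unit $U'$. If $\eta\ne0$, then $\mathcal B$ is smooth over $\C^q$
at $v$. In that case we choose a fibre coordinate that is an eigenfunction of
$\Gamma$ and that defines $H_3$ if $v\in H_3$. The units $U$ and $U'$ are
$\Gamma$-invariant, and we absorb them into $z$ and $\eta$.

Let $\lambda\in\C^*$ multiply the roots of all $P_i$ of degree $k$ by
$\lambda^K$, and multiply $z$ by $\lambda^{rk(k-1)}$. If $\eta=0$ at $v$ and the
corresponding $P_i$ has degree $k$, let $\lambda$ also multiply $\xi-c_i$ by
$\lambda^K$ and $\eta$ by $\lambda^{qk}$. All other coordinates stay fixed. This
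action preserves the $H_i$. It commutes with $\Gamma$, which acts by scaling and
by permuting factors of equal degree. The weight $rk(k-1)$ of $f$ is prime to
$p$, and the claim is proved.

Up to \'etale isomorphism only finitely many models occur, and they do not
depend on $j$.

\smallskip\noindent\emph{Step 3: special points of $W$ are negligible.} In each
model take an equivariant log resolution $\pi$ of
$\{f=0\}\cup H_1\cup H_2\cup H_3$ that is an isomorphism over $\{f\neq0\}$ near
$v$. At a point of $\pi^{-1}\{v\}$ let $x_i$, $i\in I$, be equations of the
components of $\{f=0\}$. Let $h_1,h_2,h_3$ be equations of the strict transforms
of the $H_i$. Up to units, $f=x^N$ and $\varphi=x^\alpha h_1h_2/h_3^p$. Choose
$j$ so large that $B=jN-\alpha$ has positive entries in all models. The strict
transform $\tilde W$ of $W$ is then given by
\[
h_1h_2=(\text{unit})\cdot x^Bh_3^p .
\]
Its fibre over $v$ is the part of $\pi^{-1}\{v\}$ where $h_1h_2=0$. If only one
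of $h_1,h_2$ vanishes at the point, then $\tilde W$ is smooth there and the
$x_i$ are part of a coordinate system on it. If both vanish, then $h_3$ is a
unit, and $\tilde W$ is the normal toric hypersurface $h_1h_2=x^B$ times a
smooth factor. In both cases $\tilde W\setminus\{f=0\}$ is smooth nearby.

Stratify this fibre by the vanishing of the $x_i$ and of $h_1,h_2,h_3$. The
local invariants of $(\tilde W,f,\omega)$ depend only on the local form, on $N$
and $B$, and on the orders of $\omega$ along the branches of $\{f=0\}$. So they
are constant on each connected component of a stratum. If some $N_i$ is prime to
$p$, they vanish by Lemma \ref{action}: scale $x_i$, and in the second local
form scale $h_1$ accordingly. If $p$ divides all $N_i$, then the action of
Step 2 preserves the component and has no fixed point on it, as in the proof of
Lemma \ref{action}. The component then has Euler characteristic zero. Hence $v$
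is negligible for $d=p$.

\smallskip\noindent\emph{Step 4: the remaining points.} The non-special points
of $W\cap\{f=0\}$ lie over the origin of $Y$, in the chart $z=1$. There $W$ is
the quotient of $\{w\eta=t^M\theta\}$, with $M=pj$, by a free action of
$\mu_p$. The fibre $t=0$ consists of the three pieces
\[
X_0=\{\eta=0,\ \Delta\ne1\},\qquad X_M=\{\eta\ne0,\ \Delta=1\},\qquad
X_*=\{\eta=0,\ \Delta=1\}
\]
of $\mathcal B$. In each we must remove the fixed points and divide by $\mu_p$.
Let $\chi_0,\chi_M,\chi_*$ be the resulting Euler characteristics.

The Milnor fibre $C=\{\Delta=1\}\subset\C^q$ has $\chi(C)=-1$. This is known
(compare \cite{DL95}), and we recall the reason. Ordering the roots gives an
unramified cover of $C$ of degree $p!$. This cover is also an unramified cover,
of degree $p(p-1)$, of the space of $p-2$ distinct ordered points in
$\C\setminus\{0,1\}$. The latter space has Euler characteristic
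$(-1)^{p-2}(p-2)!$.

The fixed points of $\mu_p$ in $\mathcal B$ are given by
$a_2=\cdots=a_{p-1}=\xi=0$. The piece $X_*$ is an unramified cover of $C$ of
degree $p$ and has no fixed point. So $\chi_*=-1$. The union $X_0\cup X_*$ is an
affine space with one fixed point. So $\chi_0=(1+p-1)/p=1$. The piece $X_M$
fibres over $C$, and each fibre is a smooth plane curve of degree $p$ minus $p$
points. Thus $\chi(X_M)=p(p-2)$. It contains $p$ fixed points over each of the
$p-1$ fixed points of $C$. So $\chi_M=(p-2)-(p-1)=-1$.

Along $X_0$ and $X_M$ the variety $W$ is smooth and $f=t^p$. Along $X_*$ it has
the transversal singularity $w\eta=t^M$. Its minimal resolution gives a chain of
divisors $D_0,\ldots,D_M$, where $t$ has order one and $w$ has order $i$ along
$D_i$. The ends $D_0$ and $D_M$ correspond to $X_0$ and $X_M$. The smoothness
claim is now proved, and
\[
\A_0^{(p)}(z)=(\chi_0+\chi_M)\Lambda_p=0 .
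\]
Over the other points of $Y\cap\{z=0\}$ there are only special points, so
$\A^{(p)}$ vanishes there too.

Near $X_*$ take $\theta=1$. The derivative $\partial G/\partial x$ pulls back to
a power of $t$ times $w^{p-1}P'(\xi)$, and $P'(\xi)$ is a unit. Hence, for some
integer $\nu$,
\[
\omega=(\text{unit})\cdot t^\nu w^{2-p}\,\frac{dt}t\wedge\frac{dw}w\wedge dy ,
\]
where $y$ denotes coordinates along $X_*$. So $D_i$ has numerical data
$(p,\nu-(p-2)i)$. This holds on all of $D_0$ and $D_M$, since each component of
$X_0$ and $X_M$ has points of $X_*$ in its closure. With
$\kappa_i=ps+\nu-(p-2)i$ we get
\[
Z_0^{(p)}(z,\omega;s)=\frac1{\kappa_0}-\frac1{\kappa_M}
-\sum_{i=0}^{M-1}\frac1{\kappa_i\kappa_{i+1}}
=\frac{\kappa_M-\kappa_0-M}{\kappa_0\kappa_M}
=\frac{-(p-1)M}{\kappa_0\kappa_M},
\]
which is not zero. \qed

\begin{theorem}
Let $d\ge2$, let $p$ be any prime factor of $d$, and let $n\ge p+2$. Then there
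is a counterexample of order $d$ in $n$ variables.
\end{theorem}

\noindent\emph{Proof.} Unused variables change nothing. By parts 1 and 3 of
Lemma \ref{change}, it suffices to find a counterexample of order $pL$ in $p+1$
variables, where $L>1$ is a power of $p$. For $p=2$ this is Theorem \ref{three}
with $d=4$.

Let $p$ be odd, and take $G$ as in Proposition \ref{singular}. In a
neighbourhood of $\{z=0\}\subset\C^{p+1}$ choose a log resolution $\pi$ of $zG$
that is an isomorphism outside $\{z=G=0\}$. Let $E_i$ be the components of
$\{z\circ\pi=0\}$. Let $N_i$, $A_i$ and $\nu_i-1$ be the orders along $E_i$ of
$z$, of $G$ and of the standard volume form. The strict transform $\tilde Y$ is
a log resolution of $(Y,z,\omega)$, on which $E_i\cap\tilde Y$ has numerical
data $(N_i,\nu_i-A_i)$. Take a power $L$ of $p$ larger than all $A_i$, and put
\[
F=G^2-z^{2L}.
\]

Consider a point over $\{z=G=0\}$. If it is not on $\tilde Y$, then $F$ is a
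unit times $x^{2A}$ there. As $2A_i<pL$, the point is negligible for the order
$pL$. If it is on $\tilde Y=\{u=0\}$, then $F=c_1x^{2A}u^2+c_2x^{2LN}$ with
units $c_1,c_2$, and case 1 of Corollary \ref{square} applies. Since $p$ is odd,
$pL\mid2LN_i$ is equivalent to $p\mid N_i$. Therefore
\[
Z^{(pL)}_{top,F}(s)=-Z_0^{(p)}(z,\omega;2Ls+L)\ne0 .
\]
Likewise, for $v\in\{z=G=0\}$, the class $\A_v^{(pL)}(F)$ arises from
$\A^{(p)}_v(z)=0$ by the substitution $\Lambda_N\mapsto-\Lambda_{2LN}$. The
same local forms show that all other points of $F^{-1}\{0\}$ near the origin are
smooth. By Lemma \ref{eigen}, $F$ is a counterexample of order $pL$. \qed

\end{document}
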